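\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\cC}{{\mathcal C}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\bA}{{\mathbb A}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\ve}{\varepsilon}
\newcommand{\htop}{h_{\mathrm{top}}}

\begin{document}

\title{Infinite entropy in smooth convex billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when the billiard flow in a smooth convex planar table has finite topological entropy. For a $\cC^4$ boundary this happens if and only if the curvature never vanishes. In particular, the flow inside the algebraic curve $x^4+y^4=1$ has infinite entropy. The reason is that, in the presence of a flat point, the number of collisions in each turn around the table can be prescribed freely within a large range. We also construct a strictly convex $\cC^\infty$ table for which even the collision map has infinite topological entropy.
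\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Convex billiards have served as a model of conservative dynamics since Birkhoff. Their behaviour near the boundary is governed by the curvature. If the curvature is positive and smooth enough, caustics accumulate on the boundary \cite{Lazutkin73}. If it vanishes at one point, there are no caustics \cite{Mather82} and some orbits are asymptotic to the boundary \cite{Mather91}.

Much of the work on the topological entropy of such systems concerns its positivity. For a twist map this follows from the absence of invariant circles \cite{Angenent92}, and it holds for generic tables \cite{BDDGT24,BFLS26}. Upper bounds have been studied mainly for hyperbolic billiards, starting with \cite{Chernov91}. The entropy is finite for non-degenerate semi-dispersing flows \cite{BFK98} and for the collision map of the stadium, see \cite{CT22} and references therein.

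For a smooth convex table, finiteness is less obvious than it may seem. A Lipschitz map or flow on a compact manifold has finite entropy, and this covers the collision map when the curvature is positive. However, the derivative of the map is unbounded near a flat point, and the flow can make arbitrarily many collisions in unit time in every smooth convex table. The closest result we know is due to Clarke and Ram\'irez-Ros \cite{CR24}. They consider $\cC^1$ tables made of circular arcs and exploit the jumps of the curvature to obtain a return map of infinite entropy. To our knowledge it has remained open whether the entropy of a smooth convex billiard can be infinite, either for the flow or for the map. We answer both questions, and for the flow we obtain a complete characterisation.

In section \ref{sec:positive} we fix the setting and treat $\cC^4$ tables of positive curvature. A cancellation in the derivative of the collision map shows that the flow has finite entropy.

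In section \ref{sec:flat} we prove the converse, which is our main result: a single zero of the curvature makes the entropy of the flow infinite. No genericity is required, and the zero may be of any order. Thus the conclusion holds for very simple real analytic tables. It follows from a symbolic description of orbits close to the boundary, which can be seen as a quantitative version of Mather's theorem.

Finally, in section \ref{sec:map}, we turn to the collision map. The orbits of section \ref{sec:flat} do not help here, since they make too many collisions. By a different construction we obtain a $\cC^\infty$ table, with positive curvature except at one point, whose collision map has infinite entropy.

\section{Tables of positive curvature}\label{sec:positive}

By a \emph{table} we mean a bounded convex open set $\Omega\subset\bR^2$ with $\cC^2$ boundary. Let $\gamma:\bR\to\partial\Omega$ be the counterclockwise parametrisation by arclength and $\kappa\geq0$ the curvature. A dilation only rescales time, so in this section and in the next we assume that the perimeter is one.

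The collision map $T(s,\theta)=(s_1,\theta_1)$ is a homeomorphism of $\bA=\bR/\bZ\times(0,\pi)$. Here $\gamma(s)$ is the point of collision and $\theta$ is the angle between $\gamma'(s)$ and the outgoing velocity. We call $\tau=|\gamma(s_1)-\gamma(s)|\leq\frac12$ the free flight. If $\Omega$ is strictly convex, then $T$ extends to a homeomorphism of the closed annulus, and $\htop(T)$ is the entropy of this extension.

To define the entropy of the flow, consider the unit speed billiard trajectories $c:\bR\to\overline\Omega$ having finitely many collisions in each bounded time interval. Their closure $X$, for the topology of locally uniform convergence, is compact. The \emph{billiard flow} $\Phi$ is the time shift on $X$. Its topological entropy is
\[
\htop(\Phi)=\lim_{\ve\to0}\limsup_{t\to\infty}\frac1t\ln N(t,\ve),
\]
where $N(t,\ve)$ is the least number of sets of diameter at most $\ve$, in the sup norm, that cover the restrictions of the trajectories to $[0,t]$.

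\begin{rem}\label{rem:definition}
If $K\subset\bA$ is compact and $T$-invariant, then $X$ contains the suspension of $T|_K$ with roof $\tau$. Our lower bounds are obtained on such sets. Hence they do not depend on how trajectories tangent to the boundary are treated.
\end{rem}

\begin{thm}\label{thm:finite}
If $\partial\Omega$ is $\cC^4$ and $\kappa>0$, then $\htop(\Phi)<\infty$.
\end{thm}

The point is to measure the expansion per unit time rather than per collision. For a vector $(u,v)$ tangent to $\bA$ at $z=(s,\theta)$, let $\|(u,v)\|_z=|u|\sin\theta+|v|$.

\begin{lem}\label{lem:expansion}
Under the hypotheses of Theorem \ref{thm:finite} the differential of $\tau$ is bounded, and there exists $C_\star\geq1$ such that, on all of $\bA$,
\[
C_\star^{-1}\leq\frac{\tau}{\sin\theta}\leq C_\star,\qquad
\left|\ln\frac{\sin\theta_1}{\sin\theta}\right|\leq C_\star\tau,\qquad
\|D_zT\,w\|_{Tz}\leq e^{C_\star\tau(z)}\|w\|_z.
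\]
\end{lem}

This is a Taylor expansion, which we postpone to Appendix \ref{app:expansion}.

\begin{proof}[\bfseries Proof of Theorem \ref{thm:finite}]
Let $c_z$ be the trajectory that starts with the collision $z=(s,\theta)$, and let $\tau_n=\sum_{k<n}\tau\circ T^k$. Every trajectory is a time shift, by at most one, of some $c_z$, and the shift can be discretised with $\cO(1/\ve)$ values. It is thus enough to cover the curves $c_z|_{[0,t]}$, for $t$ large depending on $\ve$, by $e^{Ct}$ sets of diameter $\ve$, with $C$ independent of $\ve$. Let
\[
R=\{z\in\bA\;:\;\sin\theta\geq e^{-t-C_\star(t+1)}\}.
\]

If $z\notin R$, then Lemma \ref{lem:expansion} shows that all the chords up to time $t$ have length $\cO(e^{-t})$. They all turn around the table in the same direction, and the ratio of each arc to its chord is $1+\cO(e^{-2t})$. Hence $|c_z(u)-\gamma(s\pm u)|=\cO(e^{-t})$ for $u\in[0,t]$. Such curves are covered by $\cO(1/\ve)$ sets.

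If $z\in R$ and $\tau_n(z)\leq t+1$, then the first $n$ collisions satisfy $\sin\theta_k\geq e^{-t-2C_\star(t+1)}$. By Lemma \ref{lem:expansion} there is $C_1$, depending only on the table, such that $e^{C_1t}$ bounds $n$, as well as the Euclidean norms of $D_zT^k$ and $d_z\tau_k$ for all $k\leq n$. Choose the first $n$ with $\tau_n(z)\geq t$, so that $\tau_n(z)\leq t+\frac12$. Let $z'\in R$ with $|z-z'|\leq e^{-(C_1+1)t}$. The bound on $d\tau_n$ prevents $\tau_n$ from reaching $t+1$ on the segment from $z$ to $z'$. Therefore the first $n$ collision points and collision times of $c_z$ and $c_{z'}$ differ by at most $e^{-t}$. It follows that $|c_z-c_{z'}|\leq2e^{-t}$ on $[0,t]$. Since $R$ is covered by $\cO(e^{2(C_1+1)t})$ balls of the above radius, the theorem follows.
\end{proof}

\section{Tables with a flat point}\label{sec:flat}

In this section we show that the positivity of the curvature is also necessary.

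\begin{thm}\label{thm:main}
If the curvature of a table is H\"older continuous and vanishes somewhere, then $\htop(\Phi)=\infty$. In particular, for a $\cC^4$ table, $\htop(\Phi)<\infty$ if and only if $\kappa>0$ everywhere.
\end{thm}

This is a consequence of a more precise result, Theorem \ref{thm:symbolic}, for which we need some notation. Choose coordinates with $\gamma(0)=0$ and $\gamma'(0)=(1,0)$. Near the origin the boundary is the graph of a convex function $g\geq0$. Set $\bar g(t)=g(t)+g(-t)$. Having fixed constants $q>2$ and $C_0\geq1$, we call $r>0$ a \emph{flat scale} if $\bar g(r)>0$ and
\begin{equation}\label{eq:flat}
\bar g(t)\leq C_0\,(t/r)^q\,\bar g(r)\qquad\text{for all }t\in[0,r].
\end{equation}

An orbit of $T$ is described by a sequence $(x_i)_{i\in\bZ}$ of real numbers, where $\gamma(x_i)$ is the $i$-th point of collision and $0<x_{i+1}-x_i<1$. We say that it has \emph{itinerary} $\mathbf n=(n_j)_{j\in\bZ}$ if no $x_i$ is an integer and, for each $j$, exactly $n_j$ of the $x_i$ belong to $(j,j+1)$. That is, the orbit makes $n_j$ collisions during its $j$-th turn around the table.

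\begin{thm}\label{thm:symbolic}
Let $\Omega$ be a table.
\begin{enumerate}[(a)]
\item Suppose that there are arbitrarily small flat scales. Then there exists $\delta>0$ such that, for infinitely many $n$, a compact invariant set $K_n\subset\bA$ contains an orbit with itinerary $\mathbf n$ for every sequence of integers $n_j\in[n,(1+\delta)n]$. The flow over $K_n$ has topological entropy at least $\ln(\delta n)$.
\item Suppose that all small $r$ are flat scales. Then there exist $\delta>0$ and $n_\star$ such that every sequence of integers with $n_j\geq n_\star$ and $|n_j/n_{j-1}-1|\leq\delta$ is the itinerary of an orbit.
\end{enumerate}
\end{thm}

\begin{rem}
Case (b) applies whenever $\bar g(t)$ is comparable to $t^q$. This includes every zero of finite order of the curvature of a $\cC^\infty$ table, and the curves $|x|^p+|y|^p=1$ with $p>2$. In such tables some trajectories make exponentially many collisions in time $t$.
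\end{rem}

The proof is variational. As in \cite{Mather91}, we minimise an action under constraints and show that the constraints are not touched. Here we constrain only the number of collisions in each turn. The main observation is that the change of action caused by one more collision is almost independent of the configuration. So collisions can be passed from one turn to the next almost for free, whereas a collision at the flat point has a definite cost.

\subsection{The action and its discrete derivative}
For $x\leq y$ define
\[
E(x,y)=\begin{cases}
y-x-|\gamma(y)-\gamma(x)|&\text{if }y-x\leq1,\\
2(y-x)-1&\text{if }y-x\geq1.
\end{cases}
\]
This function is Lipschitz, and $\partial_yE=1-\cos\vartheta(x,y)$. Here $\vartheta\in[0,\pi]$ is the angle between $\gamma(y)-\gamma(x)$ and $\gamma'(y)$, with $\vartheta=\pi$ if $y-x\geq1$. By convexity $\vartheta$ is non-increasing in $x$. Integrating, we obtain the usual crossing inequality of Aubry--Mather theory (see \cite{Bangert88}):
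\begin{equation}\label{eq:crossing}
E(x,y')+E(x',y)\leq E(x,y)+E(x',y')\qquad\text{for }x\leq x'\leq y'\leq y.
\end{equation}
In particular, the gain produced by the insertion of a point $y\in[x,z]$,
\[
G(x,y,z)=E(x,z)-E(x,y)-E(y,z),
\]
is non-negative and does not decrease when $[x,z]$ is enlarged.

A \emph{chain} with $p$ edges is a sequence $\mathbf u=(u_0\leq\dots\leq u_p)$ of \emph{vertices}. Its action is $E(\mathbf u)=\sum_iE(u_i,u_{i+1})$. Let $D_n$ be the least action of a chain from $0$ to $1$ with $n$ edges, and call \emph{optimal} a chain attaining it. Finally, let
\[
\Delta_n=D_n-D_{n+1}\geq0.
\]

\begin{lem}\label{lem:transfer}
Let $\mathbf u$, $\mathbf v$ be chains with $p\geq1$ and $p+1$ edges, such that $u_0\leq v_0$ and $v_{p+1}\leq u_p$. Then their interior vertices can be redistributed so as to form chains $\mathbf u'$, $\mathbf v'$ with $p+1$ and $p$ edges, having the same endpoints as $\mathbf u$, $\mathbf v$ respectively, and such that
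\[
E(\mathbf u')+E(\mathbf v')\leq E(\mathbf u)+E(\mathbf v).
\]
\end{lem}
\begin{proof}
Let $i$ be the first index with $u_{i+1}\geq v_{i+1}$ and $j$ the first with $u_{j+1}\geq v_{j+2}$. Then $0\leq i\leq j\leq p-1$ and $u_i\leq v_i\leq v_{i+1}\leq u_{i+1}$. By \eqref{eq:crossing} the total action does not increase if we exchange the tails, obtaining
\[
(u_0,\dots,u_i,v_{i+1},\dots,v_{p+1}),\qquad(v_0,\dots,v_i,u_{i+1},\dots,u_p).
\]
In the second chain the predecessor of $u_{j+1}$ is $v_i$ if $j=i$, and is $u_j<v_{j+1}$ otherwise. In both cases the edge ending at $u_{j+1}$ contains the edge $[v_{j+1},v_{j+2}]$ of the first chain. Exchanging the tails once more yields
\[
\begin{split}
\mathbf u'&=(u_0,\dots,u_i,v_{i+1},\dots,v_{j+1},u_{j+1},\dots,u_p),\\
\mathbf v'&=(v_0,\dots,v_i,u_{i+1},\dots,u_j,v_{j+2},\dots,v_{p+1}),
\end{split}
\]
as required.
\end{proof}

Note that the chain in the next lemma is not assumed to minimise anything.

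\begin{lem}\label{lem:exchange}
Let $k\geq3$ and let $(x_0,\dots,x_{k+1})$ be a chain with $x_0\leq0\leq x_1$ and $x_k\leq1\leq x_{k+1}$. The vertices $x_1,\dots,x_k$ can be replaced by $k+1$ vertices in $[0,1]$ so that the action decreases by at least $\Delta_{k+1}$. They can also be replaced by $k-1$ vertices in $[0,1]$ so that the action increases by at most $\Delta_{k-2}$.
\end{lem}
\begin{proof}
For the first claim apply Lemma \ref{lem:transfer} with $\mathbf u$ the given chain and $\mathbf v$ optimal with $k+2$ edges. Since $E(\mathbf v')\geq D_{k+1}$, we have $E(\mathbf u')\leq E(\mathbf u)-\Delta_{k+1}$. For the second take $\mathbf u$ optimal with $k-2$ edges and $\mathbf v=(x_1,\dots,x_k)$. Since $E(\mathbf u')\geq D_{k-1}$, we have $E(\mathbf v')\leq E(\mathbf v)+\Delta_{k-2}$.
\end{proof}

Next we check that $\Delta_n$ varies slowly. The asymptotics of $D_n$ is classical in polygonal approximation \cite{MV75}. We include the argument since our curvature has zeros.

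\begin{lem}\label{lem:asymptotics}
The sequence $\Delta_n$ is non-increasing and $n^3\Delta_n\to2\Lambda$, where $\Lambda=\frac1{24}\big(\int_0^1\kappa^{2/3}\big)^3>0$.
\end{lem}
\begin{proof}
Apply Lemma \ref{lem:transfer} with $\mathbf u$ optimal with $n$ edges and $\mathbf v$ made of the first $n+1$ edges of an optimal chain with $n+2$ edges. This gives $2D_{n+1}\leq D_n+D_{n+2}$, which is the first claim.

Since $\kappa$ is continuous, $E(x,x+\sigma)=\sigma^3(\kappa(x)^2/24+o(1))$ as $\sigma\to0$, uniformly in $x$. Thus $\sum_iE(u_i,u_{i+1})^{1/3}\to\Lambda^{1/3}$ along chains from $0$ to $1$ whose mesh tends to zero. Inserting $\lfloor\sqrt n\rfloor$ equally spaced vertices in an optimal chain does not increase its action. Hence H\"older's inequality yields $D_n\geq(\Lambda-o(1))(n+\sqrt n)^{-2}$. Conversely, for $\ve>0$, cutting $[0,1]$ into $n$ intervals of equal mass for the density $\kappa^{2/3}+\ve$ gives
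\[
\limsup_{n\to\infty}n^2D_n\leq\frac1{24}\Big(\int_0^1\kappa^{2/3}+\ve\Big)^3.
\]
Therefore $n^2D_n\to\Lambda$. By monotonicity $D_n-D_{n+k}\leq k\Delta_n\leq D_{n-k}-D_n$. We conclude by choosing $k=\lfloor\ve n\rfloor$ and letting first $n\to\infty$, then $\ve\to0$.
\end{proof}

\subsection{The cost of a collision at the flat point}
Mather observed in \cite{Mather82} that an orbit maximising the length cannot collide at a point of zero curvature. We need a quantitative form of this fact. It must be uniform in the two adjacent chords, whose lengths may be very different. For this reason we allow ourselves to delete or to insert a vertex, and not only to move one.

\begin{lem}\label{lem:barrier}
There exist $c_1,c_2\in(0,1)$ with the following property. Let $r$ be a sufficiently small flat scale and $\lambda=c_1\bar g(r)^2/r$. Then, for all $x<0<z$, at least one of the following holds:
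\begin{enumerate}[(i)]
\item $G(x,0,z)\leq\lambda/2$;
\item for some $y\in(-1,1)$, either $x<y<0$ and $G(x,y,0)\geq2\lambda$, or $0<y<z$ and $G(0,y,z)\geq2\lambda$;
\item for some $y\in(-1,1)\cap(x,z)$, we have $G(x,y,z)\geq G(x,0,z)+c_2\lambda$.
\end{enumerate}
\end{lem}
\begin{proof}
We assume that (i) and (ii) fail, and prove (iii). Take $r$ so small that $g(\pm t)\leq t$ on $[0,r]$, and note that $\lambda\to0$ as $r\to0$. We will use the inequality
\begin{equation}\label{eq:norm}
|b\mathbf e-Y|\geq b-\langle\mathbf e,Y\rangle+\frac{\langle\mathbf e^\perp,Y\rangle^2}{4b}\qquad\text{for }|\mathbf e|=1,\ |Y|\leq b.
\end{equation}
It holds because $|b\mathbf e-Y|$ and $b-\langle\mathbf e,Y\rangle$ both lie in $[0,2b]$ and their squares differ by $\langle\mathbf e^\perp,Y\rangle^2$.

First we bound the angles. Choose $z_\star\in(0,1)$ such that $\gamma(z_\star)$ makes an angle $\pi/6$ with the positive horizontal axis. The arc $\gamma([0,z_\star])$ is not straight, so $G(0,y,z_\star)>0$ for some $y$. If $z\geq z_\star$, then the monotonicity of $G$ gives (ii) for small $r$. So $z<z_\star$, and the same argument applies to $x$. Consequently $z-x<1$ and
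\[
\gamma(x)=a(-\cos\alpha,\sin\alpha),\qquad\gamma(z)=b(\cos\beta,\sin\beta),
\]
with $a,b>0$ and $\alpha,\beta\in[0,\pi/6]$. Set $m=\min\{a,b\}$ and $\phi=\alpha+\beta$.

Next we bound $m$. By symmetry we may suppose here that $g(r)\geq\bar g(r)/2$. Fix $\eta_0\in(0,1)$ with $C_0\eta_0^{q-1}\leq1/4$, and let $c_1=2^{-10}\eta_0^2$. Consider the boundary points $Z=(r,g(r))$ and $Y=(\eta_0r,g(\eta_0r))$, so that $|Y|\leq|Z|\leq2r$. By \eqref{eq:flat} we have $g(\eta_0r)\leq\eta_0g(r)/2$. Hence the distance from $Y$ to the line $\bR Z$ is at least $\eta_0\bar g(r)/8$, and \eqref{eq:norm} gives
\[
|Y|+|Z-Y|-|Z|\geq\frac{(\eta_0\bar g(r)/8)^2}{8r}=2\lambda.
\]
Since (ii) fails, $\gamma(z)$ must come before $Z$ along the boundary. Thus $m\leq2r$.

On the other hand, since (i) fails,
\begin{equation}\label{eq:phi}
\frac\lambda2<G(x,0,z)=\frac{2ab(1-\cos\phi)}{a+b+|\gamma(z)-\gamma(x)|}\leq m\phi^2.
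\end{equation}

The conclusions so far are symmetric, so we may now suppose that $a=m$. Let $t=\eta m\leq r$, with $\eta\in(0,\frac12]$ to be chosen, and let $Y_\pm=(\pm t,g(\pm t))=\gamma(y_\pm)$. Since $t<m\cos(\pi/6)$, we have $x<y_-<0<y_+<z$. Also $|Y_\pm|\leq m$. The gain from moving the vertex $0$ to $y_\pm$ is
\[
d_\pm=G(x,y_\pm,z)-G(x,0,z)=|\gamma(x)-Y_\pm|+|\gamma(z)-Y_\pm|-a-b.
\]
Applying \eqref{eq:norm} to both distances, and keeping only one quadratic term, we obtain
\[
\begin{split}
d_+&\geq t(\cos\alpha-\cos\beta)-\phi\,g(t)+\frac{t^2\sin^2\alpha}{4m},\\
d_-&\geq-t(\cos\alpha-\cos\beta)-\phi\,g(-t).
\end{split}
\]
If $\alpha\leq\phi/3$, then $\cos\alpha-\cos\beta=2\sin\frac\phi2\sin\frac{\beta-\alpha}2\geq\phi^2/8$, and we use the first line. If $\alpha\geq\phi/3$, then $\sin^2\alpha\geq\phi^2/10$, and we average the two lines. In both cases
\[
\max\{d_+,d_-\}\geq\frac{\eta^2m\phi^2}{80}-\phi\,\bar g(\eta m).
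\]
By \eqref{eq:phi} we have $\bar g(r)=\sqrt{\lambda r/c_1}\leq\phi\sqrt{2mr/c_1}$. Together with \eqref{eq:flat} and $m\leq2r$, this yields
\[
\phi\,\bar g(\eta m)\leq C_0\sqrt{2/c_1}\,(m/r)^{q-\frac12}\eta^qm\phi^2\leq2^qC_0c_1^{-1/2}\eta^qm\phi^2.
\]
Since $q>2$, we can fix $\eta$, depending only on $q$ and $C_0$, so that the right hand side is at most $\eta^2m\phi^2/160$. Using \eqref{eq:phi} again, (iii) holds with $c_2=\eta^2/320$.
\end{proof}

We call \emph{levels} the numbers $\lambda$ provided by Lemma \ref{lem:barrier}.

\subsection{Constrained minimisers}
Let $w=2\min_x|\gamma(x+\frac12)-\gamma(x)|>0$. By Lemma \ref{lem:asymptotics} we can choose $n_\star\geq4$ such that $0<\Delta_n<w$ for all $n\geq n_\star-1$. We say that a sequence $\mathbf n$ of integers $n_j\geq n_\star$ is \emph{admissible} if, for each $j$, there is a level $\lambda$ such that
\begin{equation}\label{eq:admissible}
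|\Delta_k-\lambda|\leq\tfrac13c_2\lambda\qquad\text{for }k\in\{n_{j-1}-1,\ n_{j-1},\ n_j-1,\ n_j\}.
\end{equation}

A \emph{configuration} of type $\mathbf n$ consists, for each $j\in\bZ$, of a non-decreasing list of $n_j$ points in the closed interval $[j,j+1]$, which we call the $j$-th \emph{turn}. Concatenating the turns gives a bi-infinite chain $\mathbf x=(x_i)$. It is a \emph{minimiser} if no configuration of the same type, differing from it in finitely many turns, has smaller action.\footnote{Only finitely many edges differ, so the difference of the actions is well defined.}

The configurations of a given type form a compact space in the product topology. Minimise the action of the chain formed by the turns with $|j|\leq N$, and take a limit point as $N\to\infty$. By the continuity of $E$ this is a minimiser, so minimisers of every type exist. For the same reason, limits of minimisers are minimisers.

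\begin{prop}\label{prop:orbit}
Every minimiser of admissible type $\mathbf n$ is a billiard orbit with itinerary $\mathbf n$.
\end{prop}
\begin{proof}
We compare the minimiser with configurations in which the number of points in some turn is wrong by one, and then repair them by Lemma \ref{lem:exchange}. Repairing a $j$-th turn with $n_j-1$ points lowers the action by at least $\Delta_{n_j}$. Repairing one with $n_j+1$ points raises it by at most $\Delta_{n_j-1}$.

If two vertices coincide, deleting one of them does not change the action, and the repair lowers it. If $x_{i+1}-x_i\geq1$, inserting $x_i+\frac12$ gains at least $G(x_i,x_i+\frac12,x_i+1)\geq w$, and the repair costs less. Both contradict minimality, hence $0<x_{i+1}-x_i<1$ for all $i$.

Suppose now that $x_i=j$ is an integer. Let $\lambda$ be as in \eqref{eq:admissible}, and apply Lemma \ref{lem:barrier}, translated by $j$, to $x_{i-1}<j<x_{i+1}$. Only the turns $j-1$ and $j$ are involved. In case (i) we delete $x_i$ and repair. The action changes by at most $\lambda/2-(1-c_2/3)\lambda<0$. In case (ii) we insert $y$ and repair. The action changes by at most $-2\lambda+(1+c_2/3)\lambda<0$. In case (iii) we move $x_i$ to $y$, gaining $c_2\lambda$. If the vertex stays in its turn, no repair is needed. Otherwise one turn has lost a point and the other has acquired one. After repairing both, the total change is at most
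\[
-c_2\lambda-(1-c_2/3)\lambda+(1+c_2/3)\lambda<0.
\]
Each case contradicts minimality, so no vertex is an integer.

It follows that each vertex can be moved slightly in both directions. Hence the two chords at $\gamma(x_i)$ make the same angle $\theta_i\in[0,\pi]$ with $\gamma'(x_i)$. This is the reflection law, provided $\theta_i\notin\{0,\pi\}$. If $\theta_i\in\{0,\pi\}$, then both chords lie in a supporting line and $\theta_{i\pm1}=\theta_i$. By induction all the points $\gamma(x_k)$ move monotonically along one straight segment of the boundary. For $\theta_i=0$ the sequence $(x_k)$ would be bounded. For $\theta_i=\pi$ we would have $x_{k+1}-x_k\geq\frac12$ for all $k$. Both are impossible, since every turn has at least four points.
\end{proof}

\begin{proof}[\bfseries Proof of Theorem \ref{thm:symbolic}]
By Lemma \ref{lem:asymptotics} we can choose $\delta>0$, and increase $n_\star$, so that $n_\star\geq1/\delta$ and
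\begin{equation}\label{eq:slow}
|\Delta_k-\Delta_n|\leq\tfrac1{10}c_2\Delta_n\qquad\text{for }n\geq n_\star,\ |k-n|\leq2\delta n.
\end{equation}

In case (b) the function $\bar g(r)^2/r$ is continuous, positive, and tends to zero with $r$. So all small positive numbers are levels. For $n_\star$ large, the choice $\lambda=\Delta_{n_{j-1}}$ shows that the sequences in the statement are admissible, and Proposition \ref{prop:orbit} applies.

In case (a) there are arbitrarily small levels $\lambda$. For each of them choose $n$ with $\Delta_{n+1}<\lambda\leq\Delta_n$. Then $n\to\infty$ as $\lambda\to0$. By \eqref{eq:slow}, for $n-1\leq k\leq(1+\delta)n$,
\[
|\Delta_k-\lambda|\leq\tfrac15c_2\Delta_n\leq\tfrac13c_2\lambda.
\]
Thus all sequences with values in $I=\bZ\cap[n,(1+\delta)n]$ are admissible.

Let $\Sigma$ be the set of all minimisers with type in $I^\bZ$, and let $S:\Sigma\to\Sigma$ be the shift by one turn. The space $\Sigma$ is compact, and taking the type is a factor map onto the full shift on $I^\bZ$. Hence $\htop(S)\geq\ln\#I\geq\ln(\delta n)$.

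By Proposition \ref{prop:orbit} each collision of the turn $0$ is a point of $\bA$ which depends continuously on the minimiser and determines it. These points form a compact $T$-invariant set $K_n$. The flow over $K_n$ is the suspension of $S$ with a continuous positive roof $\rho$, namely the time between the first collisions of the turns $0$ and $1$. Chords are not longer than arcs, so $\sum_{j<k}\rho\circ S^j\leq k+1$. Therefore $\int\rho\,d\mu\leq1$ for every $S$-invariant probability $\mu$. Abramov's formula and the variational principle show that the flow over $K_n$ has entropy at least $\htop(S)$.
\end{proof}

\begin{proof}[\bfseries Proof of Theorem \ref{thm:main}]
Place the origin at a boundary point of the set $\{\kappa=0\}$, which is closed, non-empty and proper. Then $\bar g(t)>0$ for small $t>0$. Moreover $\bar g(t)=\cO(t^{2+\nu})$, where $\nu$ is a H\"older exponent of $\kappa$. Let $q=2+\nu/2$ and $C_0=1$. The function $\bar g(t)/t^q$ is positive and tends to zero with $t$. So, for each small $r_1$, it attains its maximum on $(0,r_1]$ at some $r$, and this $r$ is a flat scale. Theorem \ref{thm:symbolic}(a) and Remark \ref{rem:definition} give $\htop(\Phi)=\infty$. The last assertion follows from Theorem \ref{thm:finite}.
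\end{proof}

\section{The collision map}\label{sec:map}

The above construction yields about $n$ choices every $n$ collisions, hence only a small amount of entropy for $T$. To make $\htop(T)$ infinite we need many choices at a fixed proportion of the collisions.

\begin{thm}\label{thm:map}
There exists a $\cC^\infty$ table, whose curvature vanishes at exactly one point, such that $\htop(T)=\infty$.
\end{thm}

The table is a smoothing of a polygon with infinitely many vertices. The orbits are obtained by pinning each collision near a vertex, in the spirit of the anti-integrable limit \cite{AA90}.

A \emph{window} is a closed arc of the boundary of a strictly convex table. Consider three windows $I,J,K$, with $J$ disjoint from $I\cup K$. We say that $(I,J,K)$ is \emph{pinned} if, for all $U\in I$ and $W\in K$, the function $Y\mapsto|U-Y|+|Y-W|$ has, at both endpoints of $J$, a positive derivative in the direction that enters $J$.

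\begin{lem}\label{lem:windows}
If all consecutive triples of a cyclic sequence of windows are pinned, then some periodic orbit visits the windows in the given order.
\end{lem}
\begin{proof}
Maximise the length of the closed polygonal line over the product of the windows. No vertex of a maximiser is an endpoint of its window. Hence the reflection law holds at every vertex.
\end{proof}

\subsection{The table}
Let $\omega(t)=-\sqrt{1-t^2}$. We will use that $\omega''\geq1$ and that
\begin{equation}\label{eq:ellipse}
\omega'(t)=\frac12\left(\frac{\omega(t)}{t+1}+\frac{\omega(t)}{t-1}\right).
\end{equation}
That is, the slope of the tangent is the mean of the slopes of the chords to $(\pm1,0)$. This is the focal property of a very thin ellipse. Let $\omega_k$ be the piecewise linear interpolation of $\omega$ at $\pm1$ and at the points $t_{k,i}=i/(2k)$, $1\leq i\leq k$. Note that $|\omega_k'|\leq2$.

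On $I_k=[\frac1{k+1},\frac1k]$ let $t\in[-1,1]$ be the increasing affine coordinate. Define an even, continuous function $P$ by $P(0)=0$ and
\[
P'(x)=4^{-k}\left(1+\tfrac1{100}\,\omega_k'(t)\right)\qquad\text{for }x\in I_k.
\]
Then $4^kP'\in[0.98,1.02]$ on $I_k$, and $P$ is convex. For $x>0$ its corners are the points $1/k$ and the points of $I_k$ with $t=t_{k,i}$. From now on we consider only $|x|<1/(k_0-1)$, where $k_0$ is large.

To each of the above corners attach the interval of radius $k^{-4}$ centred at it. These intervals are disjoint. In $P''$ replace each point mass by a bump of the same mass supported in the corresponding interval, obtained by rescaling a fixed smooth, even, non-negative function. Do the same for $x<0$. This gives a convex function $g_0$ that agrees with $P$ outside the intervals. On $I_k$ we have $|g_0^{(l)}|\leq C_l4^{-k}k^{4l}$ for every $l\geq1$. So $g_0$ is $\cC^\infty$ and all its derivatives vanish at zero. Set
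\[
g(x)=g_0(x)+e^{-1/x^2},\qquad g(0)=0.
\]
Then $g$ is $\cC^\infty$, and $g''>0$ except at zero.

It remains to close the curve. Let $\xi=1/k_0$ and
\[
F_1=g(x)-y,\qquad F_2=y-g(\xi)-\xi^2+x^2.
\]
The set $\{F_1<0,\,F_2<0\}$ is a convex lens with corners $(\pm\xi,g(\xi))$. To round them, take $\nu>0$ small and a smooth even function $\chi$ with $\chi(u)=|u|$ for $|u|\geq\nu$ and $\chi''>0$ on $(-\nu,\nu)$. Define
\[
\Omega=\{F<0\},\qquad F=F_1+F_2+\chi(F_1-F_2).
\]
The function $F$ is smooth and convex. Its Hessian is positive definite where $|F_1-F_2|<\nu$, and $F=2\max\{F_1,F_2\}$ elsewhere. Hence $\Omega$ is a $\cC^\infty$ table whose curvature vanishes only at the origin. It coincides with the lens outside neighbourhoods of the corners that shrink as $\nu\to0$.

\subsection{The windows}
For $k\geq k_0$ let $B_{k,i}$ be the graph of $g$ over the interval attached to $t_{k,i}$. For $k>k_0$ let $A_k$ be the graph over the interval attached to $1/k$. Finally let $A_{k_0}=\partial\Omega\cap\{x\geq\xi-\zeta\}$, with $\zeta>0$. We choose first $k_0$ large, then $\zeta$ small, then $\nu$ small. A bar denotes the mirror image in the vertical axis.

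\begin{lem}\label{lem:pinned}
For all $i,j$ the following triples are pinned:
\begin{enumerate}[(a)]
\item $(A_{k+1},B_{k,i},A_k)$ for $k\geq k_0$;
\item $(B_{k,i},A_k,B_{k-1,j})$ and $(\bar A_k,A_k,B_{k-1,j})$ for $k>k_0$;
\item $(B_{k_0,i},A_{k_0},\bar A_{k_0})$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $U,Y,W$ lie on the graph of $g$, ordered from left to right. Let $\varphi_-<\psi<\varphi_+$ be the inclinations of $UY$, of the tangent at $Y$, and of $YW$. The derivative of $|U-Y|+|Y-W|$, as $Y$ moves to the right, is $\cos(\psi-\varphi_-)-\cos(\varphi_+-\psi)$. It has the sign of $\frac12(\varphi_-+\varphi_+)-\psi$.

For the moment replace $A_{k_0}$ by the single point $(\xi,g(\xi))$. In (a) and (b) each chord has horizontal length at least $|I_k|/4$. Its endpoints differ from the corresponding vertices of the graph of $P$ by $\cO(k^{-4})$ horizontally and by $\cO(4^{-k}k^{-4})$ vertically. All slopes are $\cO(4^{-k})$. Hence, up to errors $\cO(4^{-k}k^{-2})$, the angles $\varphi_\pm$ equal the slopes of the corresponding chords of $P$. Up to the same errors, at the left and right endpoints of the middle window $\psi$ equals the left and right derivative of $P$ at the middle vertex. So it suffices that the mean of the two chord slopes of $P$ lies between these derivatives, with a margin of order $4^{-k}k^{-1}$.

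In case (a), equation \eqref{eq:ellipse} shows that the mean is $4^{-k}(1+\omega'(t_{k,i})/100)$. Since $\omega''\geq1$, the one-sided derivatives of $\omega_k$ at $t_{k,i}$ lie on opposite sides of $\omega'(t_{k,i})$, at distance at least $1/(4k)$. This is the required margin. The inequalities are strict, so they persist when $(\xi,g(\xi))$ is replaced by the small window $A_{k_0}$.

In case (b) measure the slopes in units of $4^{-k}$. The left derivative is at most $1.02$ and the right derivative is at least $3.92$. The mean belongs to $[2.45,2.55]$ for the first triple and to $[1.96,2.04]$ for the second.

In case (c) let $Y$ be either endpoint of $A_{k_0}$. The unit tangent entering the window, and the directions of $Y-U$ and $Y-W$, are all close to $(1,0)$. So the derivative is positive.
\end{proof}

\begin{proof}[\bfseries Proof of Theorem \ref{thm:map}]
Fix $m>k_0$ and consider the words
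\[
A_m\,B_{m-1,*}\,A_{m-1}\cdots B_{k_0,*}\,A_{k_0}\,\bar A_{k_0}\,\bar B_{k_0,*}\cdots\bar A_{m-1}\,\bar B_{m-1,*}\,\bar A_m,
\]
where each index $*$ is chosen freely. They have length $L=4(m-k_0)+2$ and there are $M=\prod_{k=k_0}^{m-1}k^2$ of them. Being pinned is preserved by the mirror symmetry and by reversing a triple. So, by Lemmata \ref{lem:windows} and \ref{lem:pinned}, every cyclic concatenation of $l$ such words is followed by a periodic orbit. The windows involved are finitely many and disjoint. Hence we obtain $M^l$ orbit segments of length $lL$ which are separated by a distance independent of $l$. Thus
\[
\htop(T)\geq\frac{\ln M}L=\frac{2\sum_{k=k_0}^{m-1}\ln k}{4(m-k_0)+2},
\]
and the right hand side tends to infinity with $m$.
\end{proof}

\begin{rem}
For a given $m$ we used finitely many conditions, all open in the $\cC^1$ topology. Hence every $\cC^\infty$ neighbourhood of $\Omega$ contains tables of positive curvature whose collision map has arbitrarily large entropy.
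\end{rem}

\subsection{Conclusions and comparisons}
Theorem \ref{thm:symbolic} should be compared with the symbolic dynamics of \cite{CR24}, where sliding orbits in circular polygons are likewise coded by counting collisions. That proof rests on the explicit dynamics along circular arcs and on the discontinuities of the curvature. The authors point out that it does not apply to $\cC^2$ boundaries. Here no formula for the return map is needed, which is why arbitrary zeros of the curvature can be treated.

For tables with a flat point, \cite{Mather82,Mather91} give orbits approaching the boundary, but no rate, and \cite{Angenent92} gives no lower bound on the entropy beyond positivity. The lack of quantitative information on the entropy of the tables $|x|^p+|y|^p<1$ is listed among the open questions of \cite{JK96}. For the flow and $p>2$, Theorem \ref{thm:main} shows that the entropy is infinite.

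Two points are not settled here. We do not know whether the regularity $\cC^4$ in Theorem \ref{thm:finite} is optimal. Also, for the collision map we have an example, but not a characterisation of the smooth tables of infinite entropy.

\appendix
\section{Proof of Lemma \ref{lem:expansion}}\label{app:expansion}

Write $\kappa_0=\kappa(s)$ and $\kappa_1=\kappa(s_1)$. We start from the standard formulae (see \cite[Part V]{KS86}) $d\tau=\cos\theta_1\,ds_1-\cos\theta\,ds$ and
\[
DT=\frac1{\sin\theta_1}
\begin{pmatrix}
\kappa_0\tau-\sin\theta&\tau\\
\kappa_0\kappa_1\tau-\kappa_0\sin\theta_1-\kappa_1\sin\theta&\kappa_1\tau-\sin\theta_1
\end{pmatrix}.
\]
On compact subsets of $\bA$ the lemma is obvious. Reversing the orientation exchanges the two ends of $\bA$. So we may assume that $\theta$, and hence $\sigma=s_1-s>0$, is small.

Let $\psi(u)=\int_0^u\kappa(s+v)\,dv$. Then $\tau e^{i\theta}=\int_0^\sigma e^{i\psi(u)}du$ and $\theta+\theta_1=\psi(\sigma)$. Since $\kappa$ is $\cC^2$, on $[s,s_1]$ it differs from its linear interpolation by $\cO(\sigma^2)$. Therefore, up to errors $\cO(\sigma^3)$,
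\[
\tau=\sigma,\qquad\sin\theta=\frac\sigma6(2\kappa_0+\kappa_1),\qquad\sin\theta_1=\frac\sigma6(\kappa_0+2\kappa_1).
\]
As $\kappa>0$ and $\kappa_1-\kappa_0=\cO(\sigma)$, the first two inequalities of the lemma follow. Moreover, the diagonal entries of $DT$ are $1+\cO(\sigma)$ and the upper right entry is $\cO(1)$. In the remaining entry there is a cancellation:
\[
\kappa_0\kappa_1\tau-\kappa_0\sin\theta_1-\kappa_1\sin\theta=-\frac\sigma6(\kappa_1-\kappa_0)^2+\cO(\sigma^3)=\cO(\sigma^3).
\]
So the lower left entry is $\cO(\sigma^2)$. In particular $DT$, and with it $d\tau$, is bounded. Finally, if $(u_1,v_1)=D_zT(u,v)$, then for some constant $C$
\[
|u_1|\sin\theta_1\leq(1+C\sigma)|u|\sin\theta+C\sigma|v|,\qquad
|v_1|\leq C\sigma|u|\sin\theta+(1+C\sigma)|v|.
\]
Adding the two inequalities concludes the proof.\qed

\begin{thebibliography}{99}

\bibitem{Angenent92} S.~B. Angenent, \emph{A remark on the topological entropy and invariant circles of an area preserving twistmap}, Twist mappings and their applications, IMA Vol. Math. Appl. \textbf{44}, Springer, 1992, 1--5.

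\bibitem{AA90} S. Aubry and G. Abramovici, \emph{Chaotic trajectories in the standard map. The concept of anti-integrability}, Physica D \textbf{43} (1990), 199--219.

\bibitem{BFLS26} I. Baldom\'a, A. Florio, M. Leguil and T. M.-Seara, \emph{Chaoticity of generic analytic convex billiards}, arXiv:2605.19897.

\bibitem{Bangert88} V. Bangert, \emph{Mather sets for twist maps and geodesics on tori}, Dynamics Reported \textbf{1}, Wiley, 1988, 1--56.

\bibitem{BDDGT24} M. Bessa, G. Del Magno, J. Lopes Dias, J.~P. Gaiv\~ao and M.~J. Torres, \emph{Billiards in generic convex bodies have positive topological entropy}, arXiv:2201.01362.

\bibitem{BFK98} D. Burago, S. Ferleger and A. Kononenko, \emph{Topological entropy of semi-dispersing billiards}, Ergodic Theory Dynam. Systems \textbf{18} (1998), 791--805.

\bibitem{Chernov91} N.~I. Chernov, \emph{Topological entropy and periodic points of two-dimensional hyperbolic billiards}, Funct. Anal. Appl. \textbf{25} (1991), 39--45.

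\bibitem{CT22} J. \v{C}in\v{c} and S. Troubetzkoy, \emph{An upper bound on topological entropy of the Bunimovich stadium billiard map}, arXiv:2203.15344.

\bibitem{CR24} A. Clarke and R. Ram\'irez-Ros, \emph{Chaotic properties of billiards in circular polygons}, Comm. Math. Phys. (2024), arXiv:2309.09892.

\bibitem{JK96} M. Jeng and O. Knill, \emph{Billiards in the $l^p$ unit balls of the plane}, Chaos Solitons Fractals \textbf{7} (1996), 543--554.

\bibitem{KS86} A. Katok and J.-M. Strelcyn, \emph{Invariant manifolds, entropy and billiards; smooth maps with singularities}, Lecture Notes in Math. \textbf{1222}, Springer, 1986.

\bibitem{Lazutkin73} V.~F. Lazutkin, \emph{The existence of caustics for a billiard problem in a convex domain}, Math. USSR Izv. \textbf{7} (1973), 185--214.

\bibitem{Mather82} J.~N. Mather, \emph{Glancing billiards}, Ergodic Theory Dynam. Systems \textbf{2} (1982), 397--403.

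\bibitem{Mather91} J.~N. Mather, \emph{Variational construction of orbits of twist diffeomorphisms}, J. Amer. Math. Soc. \textbf{4} (1991), 207--263.

\bibitem{MV75} D.~E. McClure and R.~A. Vitale, \emph{Polygonal approximation of plane convex bodies}, J. Math. Anal. Appl. \textbf{51} (1975), 326--358.

\end{thebibliography}

\end{document}
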